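\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand\eps{\varepsilon}
\newcommand\cA{\mathcal A}
\newcommand\cD{\mathcal D}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}

\title{The collinear helium atom is hyperbolic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the trapped orbits of the classical collinear helium atom correspond one-to-one to their sequences of collisions, that all periodic orbits are hyperbolic, and that almost every orbit ionizes. The same holds for every nuclear charge $Z\geq 2$.
\end{abstract}

\maketitle

\section*{Introduction}

The subject of this paper is the motion of two electrons on a line, one on each side of a fixed nucleus. Each electron falls onto the nucleus and rebounds, so an orbit produces a sequence of $1$'s and $2$'s recording which electron collides. We show that an orbit on which neither electron escapes is determined by this sequence, and we determine which sequences occur. We also show that a randomly chosen orbit loses an electron.

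Here is the setting. Let $Z$ be the charge of the nucleus, so that helium is the case $Z=2$, and put $\eps=1/Z$. In suitable units the Hamiltonian is
$$
H=\frac{p_1^2+p_2^2}{2}-\frac1{r_1}-\frac1{r_2}+\frac{\eps}{r_1+r_2},
$$
where $r_i>0$ is the distance from electron $i$ to the nucleus. This is known as the $eZe$ configuration. All negative energies are equivalent under scaling, and we take $H=-1$. A binary collision $r_i=0$ is continued as an elastic bounce, whereas an orbit stops at a triple collision $r_1=r_2=0$. An orbit {\em ionizes} if one of the $r_i$ tends to infinity. It is {\em trapped} if each electron collides infinitely often, both in the future and in the past. A trapped orbit need not be bounded. Once one of its collisions is marked as the zeroth, it has an {\em itinerary} in $\{1,2\}^{\ZZ}$.

We recall what is known. On numerical evidence, Ezra, Richter, Tanner and Wintgen \cite{ERTW,WRT,RTW} conjectured that this system is completely chaotic: its periodic orbits are all unstable and are labelled one-to-one by binary sequences. Their semiclassical computation of the spectrum of helium is a sum over periodic orbits that relies on this labelling; see the survey \cite{TRR}. The motion near triple collision was analyzed by Wannier \cite{Wa}, by Bai, Gu and Yuan \cite{BGY} and by Sano \cite{Sa}, who also gave further numerical evidence for hyperbolicity. We know of no earlier proof of uniqueness of the orbit with a given itinerary, or of hyperbolicity of all periodic orbits, for any value of $Z$. The closest theorem known to us is Montgomery's \cite{Mo}. It concerns the planar three-body problem with a $1/r^2$ potential, where a unique coding follows from negative curvature of the Jacobi--Maupertuis metric.

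Our result is the following.

\begin{mainthm}\label{t=main}
Let $Z\geq 2$.
\begin{enumerate}
\item Every sequence in $\{1,2\}^{\ZZ}$ that is not eventually constant in either direction is the itinerary of exactly one marked trapped orbit.
\item Every periodic orbit is hyperbolic.
\item Almost every orbit, with respect to Liouville measure, ionizes both in the future and in the past.
\end{enumerate}
\end{mainthm}

The theorem covers helium and all positive two-electron ions. Our estimates do not reach the negative hydrogen ion, $Z=1$. Two neighboring problems show that the conclusions cannot follow from soft arguments:
\begin{itemize}
\item when both electrons lie on the same side of the nucleus, computations find a stable periodic orbit, the frozen planet \cite{RTW} (see \cite{CFV} for an existence proof);
\item the anisotropic Kepler problem has a similar binary coding \cite{Gu,De}, but for weak anisotropy computations find stable orbits and repeated codes \cite{SSK}.
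\end{itemize}

Our strategy is taken from the proof by Burns, Masur and Wilkinson \cite{BMW} that the Weil--Petersson geodesic flow is ergodic. That flow is also incomplete, and they control it near the singularities by comparison in a Riccati equation. The theory of Katok and Strelcyn \cite{KS} then yields absolutely continuous invariant manifolds of uncontrolled size. Their key idea is to obtain the missing global information from convexity, together with returns to a compact set, after which Hopf's argument \cite{Ho} can be applied directly.

We divide the work in the same way, but there is no negatively curved metric at hand, and convexity has to be proved. The transverse variational equation reduces to a scalar Riccati equation whose forcing term has the sign of $-p_1p_2$. This term acts like negative curvature while one electron rises and the other falls, and like positive curvature otherwise. We construct explicit subsolutions showing that, between consecutive zeros of $p_1p_2$, the first effect always wins. This gives an invariant cone in the sense of Wojtkowski \cite{Wo}.

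From the cone we deduce our substitute for geodesic convexity: along a curve tangent to the cones, the orbits with a given finite itinerary form an interval. Together with returns to a compact set, this proves (1). For (3), Hopf's argument shows that if the trapped set had positive measure, it would contain almost every point of some local unstable manifold. Convexity shows that such a manifold, however short, contains an orbit of triple collision. The orbits near that one are not trapped.

Sections~\ref{s=atom} and \ref{s=var} contain background. Section~\ref{s=criterion} derives the conclusions of Theorem~\ref{t=main} from two assumptions, which are verified in Sections~\ref{s=barriers} and \ref{s=final}. The hypotheses of \cite{KS} are checked in the appendix.

\subsection{The case of large nuclear charge}
The following heuristic computation is not used in the proofs, but it explains the constants in Section~\ref{s=barriers}. To first order in $\eps$, the Riccati equation is $\dot S=-2\eps p_1p_2/(r_1+r_2)^3$. The delicate orbits are those on which the electrons fall together and collide almost simultaneously. Model both by parabolic Kepler orbits, with electron $1$ colliding first, and measure $S$ in units of $\eps|p_2|/r_2^2$ evaluated at that collision. The loss in $S$ before the collision, and the gain from then until $r_1=r_2$, are
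$$
\int_0^1\frac{2(1-w^{3/2})^{2/3}}{(1+w)^3}\,dw\approx0.61
\qquad\text{and}\qquad
\int_0^1\frac{2(1+w^{3/2})^{2/3}}{(1+w)^3}\,dw\approx0.86 .
$$
In effect, we prove that $0.7$ separates the loss from the gain in every such passage and for every $\eps\leq1/2$.

\section{Background on the collinear atom}\label{s=atom}

\subsection{Equations of motion and regularization}
Throughout the paper, $0<\eps\leq 1/2$. We write
$$
R=r_1+r_2,\qquad x=\frac{r_1}R,\qquad y=\frac{r_2}R,\qquad
f_i=\frac1{r_i^2}-\frac{\eps}{R^2},\qquad h_i=\frac{p_i^2}2-\frac1{r_i}.
$$
Then $f_i\geq 1/(2r_i^2)$, and
\begin{equation}\label{e=motion}
\dot r_i=p_i,\qquad \dot p_i=-f_i,\qquad \dot h_i=\frac{\eps p_i}{R^2},\qquad h_1+h_2+\frac{\eps}{R}=H .
\end{equation}
The equations are invariant under time reversal, under exchange of the electrons, and under the scaling $(r,p,t,H)\mapsto(cr,c^{-1/2}p,c^{3/2}t,H/c)$.

Define phases $\phi_i$ by $p_i=\cot(\phi_i/2)$, as in Moser's regularization of the Kepler problem. The energy relation becomes
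\begin{equation}\label{e=reg}
r_1=\frac{2\sin^2(\phi_1/2)}{\cos^2(\phi_1/2)+2\sin^2(\phi_1/2)\,(h_2+\eps/R-H)} .
\end{equation}
By the implicit function theorem, $(\phi_1,r_2,p_2)$ can be used as coordinates across a binary collision of electron $1$, and similarly for electron $2$. Let $\Sigma$ be the surface $H=-1$ with the binary collisions added. If $X$ is the Hamiltonian vector field, then $r_1r_2X$ is smooth and nonvanishing on $\Sigma$ and is transverse to the collision surfaces. It also depends smoothly on the energy. The functions $h_i$ and
$$
u_i=\frac{dt}{d\phi_i}=\frac{1+p_i^2}{2f_i}
$$
are smooth on $\Sigma$, and $u_i$ vanishes exactly where $r_i=0$. We lift the phases to $\RR$. They increase strictly along orbits, and electron $i$ collides when $\phi_i\in2\pi\ZZ$. Each set $\{c^{-1}\leq R\leq c,\ h_1\leq0,\ h_2\leq0\}$ is compact in $\Sigma$.

\subsection{Arcs and aphelia}
The collisions of electron $i$ divide its motion into {\em arcs}, on each of which $r_i$ is concave. The electron {\em rises} when $p_i>0$, {\em falls} when $p_i<0$, and is at {\em aphelion} when $p_i=0$. The value of $r_i$ at aphelion is the {\em height} of the arc.

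A rising electron either reaches an aphelion or {\em escapes}, meaning that $r_i\to\infty$. Since $H<0$, at most one electron escapes. By \eqref{e=motion}, $h_i$ increases while the electron rises and decreases while it falls. Hence {\em $h_i<0$ on every arc that contains an aphelion}, and a rising electron with $h_i\geq0$ escapes.

\begin{lemma}\label{l=basic}
The following statements hold, as do those obtained from them by symmetry.
\begin{enumerate}
\item If $h_2\leq0$ at an aphelion of electron $1$, then $r_1\geq1/2$ there.
\item There is a constant $C$ such that, while electron $1$ travels between $r_1=2$ and $r_1=\varrho>2$ with $h_1\leq0$, electron $2$ collides at least $\varrho/C-C$ times.
\item Collisions do not accumulate in finite time. In forward time, either both electrons collide infinitely often, or one escapes, or the orbit ends in a triple collision at which $p_1,p_2\to-\infty$.
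\end{enumerate}
\end{lemma}

\begin{proof}
At an aphelion of electron $1$, the energy relation gives
\begin{equation}\label{e=aph}
h_2\geq-1+\frac1{2r_1},
\end{equation}
which proves (1). While $r_1\geq2$ we have $h_2\leq-1+1/r_1\leq-1/2$. Then $r_2\leq2$ and $\ddot r_2\leq-1/8$, so electron $2$ collides at bounded intervals. As $|p_1|\leq1$ there, (2) follows.

On a forward half-orbit $h_2$ is bounded above. Indeed, it is negative on arcs with an aphelion, it decreases during an initial fall, and $\dot h_2\leq\eps\dot r_2/r_2^2$ during a final rise. By \eqref{e=aph} the heights of the arcs of electron $1$ are bounded below, and hence so are their durations. The same holds for electron $2$.

If the orbit ends at a finite time $t_*$, then $r_1$ and $r_2$ converge, by concavity. Both limits are zero, since otherwise the orbit would converge in $\Sigma$. If $p_i$ stayed bounded, we would have $r_i=O(t_*-t)$ and $\int f_i\,dt=\infty$, a contradiction.
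\end{proof}

\subsection{Liouville measure}
Let $\Lambda^+$ be the set of points of $\Sigma$ for which both electrons collide infinitely often in the future. Define $\Lambda^-$ in the same way using the past, so that $\Lambda=\Lambda^+\cap\Lambda^-$ is the trapped set. Both arguments in the next proof are classical; the second is Schwarzschild's capture argument.

\begin{lemma}\label{l=capture}
The orbits of triple collision form a null set, and $\Lambda^+$, $\Lambda^-$ and $\Lambda$ agree up to null sets.
\end{lemma}

\begin{proof}
In polar coordinates on the $(r_1,r_2)$-plane, the flux through the circle of radius $\varrho$ is $\int d\theta\,dp_\theta$, taken over a region where $p_\theta^2\leq2\varrho(\sec\theta+\csc\theta)$. This is $O(\sqrt\varrho)$. Letting $\varrho\to0$ shows that the points reaching triple collision within a given time form a null set.

The surface $r_1=r_2$ is transverse to the flow, except along the symmetric orbit $r_1\equiv r_2$. It has finite symplectic area, because $R\leq4$ and $p_i=O(R^{-1/2})$ on it. Its return map is injective and area preserving, and sends the trace of $\Lambda^+$ into itself. Hence almost every point of this trace has infinitely many past returns, and so lies in $\Lambda^-$. Now reverse time.
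\end{proof}

\section{Background on the variational equation}\label{s=var}

\subsection{Transverse coordinates}
Put $\kappa=2\eps/R^3$ and $K_i=2/r_i^3-\kappa>0$. For a vector tangent to $\Sigma$, define
$$
D=\frac{\delta p_1}{f_1}-\frac{\delta p_2}{f_2}=u_2\,\delta\phi_2-u_1\,\delta\phi_1,\qquad
\eta=p_1\delta p_1+f_1\delta r_1=-p_2\delta p_2-f_2\delta r_2 .
$$
Thus $D$ is the delay of electron $1$ relative to electron $2$, and $\eta$ measures a transfer of energy to electron $1$. These are smooth $1$-forms on $\Sigma$, including the collision surfaces, and their common kernel is the direction of the flow.

We have $\dot f_1=-K_1p_1+\kappa p_2$ and $\delta\dot p_1=K_1\delta r_1-\kappa\,\delta r_2$, with symmetric formulas for electron $2$. They give
$$
f_1\frac d{dt}\frac{\delta p_1}{f_1}=-\kappa p_2D+\Big(\frac{K_1}{f_1}+\frac\kappa{f_2}\Big)\eta,
\qquad \dot\eta=\kappa(p_2\delta r_1-p_1\delta r_2).
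$$
Consequently, the linearized flow satisfies
\begin{equation}\label{e=lin}
\dot D=-gD+m\eta,\qquad \dot\eta=-\kappa p_1p_2D+g\eta,
\end{equation}
where
$$
g=\kappa\Big(\frac{p_1}{f_2}+\frac{p_2}{f_1}\Big),\qquad
m=\frac{K_1}{f_1^2}+\frac{K_2}{f_2^2}+\frac{2\kappa}{f_1f_2}>0 .
$$
The coefficients of \eqref{e=lin} are integrable across binary collisions, and its transition matrices have determinant $1$.

\subsection{The Riccati equation and barriers}
For a function $S$ along an orbit segment, set
$$
\Delta[S]=-\kappa p_1p_2+2gS-mS^2-\dot S .
$$
The slope $\eta/D$ satisfies $\Delta=0$. We call $S$ a {\em barrier} if it is continuous, is $C^1$ outside a finite set, and satisfies $\Delta[S]\geq0$. Exchanging the electrons preserves barriers. If $S(t)$ is a barrier, then $-S(-t)$ is a barrier along the reversed orbit.

\begin{lemma}\label{l=barrier}
Let $S$ be a barrier on $[t_0,t_1]$, let $(D,\eta)$ be a nonzero solution of \eqref{e=lin}, and put $Y=\eta-SD$. If $D,Y\geq0$ at $t_0$, then $D>0$ and $Y\geq0$ on $(t_0,t_1]$. If also $\Delta[S]>0$ on some subinterval, then $Y(t_1)>0$.
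\end{lemma}

\begin{proof}
We have $\dot D=(mS-g)D+mY$ and $\dot Y=\Delta[S]D+(g-mS)Y$. The off-diagonal coefficients are nonnegative, and $m>0$. All coefficients are integrable; for $\Delta[S]$ this holds because it is nonnegative and has a bounded primitive.
\end{proof}

\section{A criterion for unique coding and ionization}\label{s=criterion}

An {\em aphelion time} is a time at which either electron is at aphelion. Consider the following two assumptions.
\begin{itemize}
\item[I.] {\em Positivity.} Suppose that $t_0$ is an aphelion time and that $h_1,h_2\leq0$ on $[t_0,t_1]$, where $t_1>t_0$. If a nonzero solution of \eqref{e=lin} has $D,\eta\geq0$ at $t_0$, then $D(t_1)>0$. If $t_1$ is an aphelion time, then also $\eta(t_1)>0$.
\item[II.] {\em Close encounters ionize.} There is $R_0\in(0,1/2)$ with the following property. Suppose that both electrons fall, with $h_1,h_2\leq0$, from a point where $R\geq1/2$ until electron $1$ has a binary collision with $R<R_0$. Then electron $1$ escapes on its next arc.
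\end{itemize}

\begin{theorem}\label{t=criterion}
Assumptions I and II imply conclusions (1)--(3) of Theorem~\ref{t=main}.
\end{theorem}

We assume I and II for the rest of this section, and begin with two direct consequences.

First, as long as $h_1,h_2\leq0$, the transition matrix of \eqref{e=lin} between two distinct aphelion times has positive entries and determinant $1$. Such a matrix is hyperbolic, which proves conclusion (2). Moreover, if its off-diagonal entries are $a$ and $a'$, it multiplies
$$Q=D\eta$$
by at least $1+2aa'>1$ on the positive quadrant.

Second, orbits that do not ionize stay away from triple collision.

\begin{lemma}\label{l=away}
Suppose that each of the three arcs meeting a binary collision, two of the colliding electron and one of the other, contains an aphelion. Then $R\geq R_0$ at the collision. In particular, $R\geq R_0$ on $\Lambda$.
\end{lemma}

\begin{proof}
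By symmetry, we may assume that electron $1$ collides and that $p_2\leq0$. If $p_2=0$, use Lemma~\ref{l=basic}(1). Otherwise both electrons have been falling since the last aphelion time, when $R\geq1/2$, and II applies. The last statement follows because $R$ is concave between collisions.
\end{proof}

\subsection{Convexity}
Let $\cA$ be the section $\{\phi_1=\pi,\ h_2<0\}$, with $\phi_2$ lifted to $\RR$. Increasing $r_1$ with $p_1=0$ and with $\phi_2$ and the energy fixed decreases $h_2$. Thus $(r_1,\phi_2)$ are coordinates on $\cA$, and for each $\phi_2$ the allowed values of $r_1$ form a half-line containing $(1,\infty)$. On $\cA$ we have $D=u_2\delta\phi_2$ and $\eta=f_1\delta r_1$.

A {\em monotone curve} is a piecewise $C^1$ curve in $\cA$, parametrized by $\lambda$ in an interval $I$, along which $r_1$ and $\phi_2$ are nondecreasing and $(D,\eta)\neq0$ for all but finitely many $\lambda$. We choose the lift so that $\phi_2\geq\pi$ on the curve, and we start all its orbits at time $0$.

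The {\em word} of $\lambda$ lists in order the events $\phi_i\in\{2\pi,4\pi,\dots\}$, each recorded by its index $i$. Any such values already reached by $\phi_2$ at time $0$ are listed first. For a finite word $\omega$ with $n_i$ letters equal to $i$, let $I_\omega$ be the set of $\lambda$ whose word begins with $\omega$ and for which each $\phi_i$ eventually exceeds $2\pi n_i+\pi$. The last condition says that neither electron escapes on the arc that it occupies after $\omega$. The set $I_\omega$ is open in $I$. For $\lambda\in I_\omega$, we have $h_1,h_2<0$ from time $0$ until the first collision after $\omega$.

\begin{proposition}[Convexity]\label{p=convex}
For every monotone curve, each $I_\omega$ is an interval. Let $J_i$ be the set of $\lambda\in I_\omega$ whose word begins with $\omega i$. Then:
\begin{enumerate}
\item $J_1$ is an initial segment of $I_\omega$, $J_2$ is a final segment, and the remaining points of $I_\omega$ give triple collisions;
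\item $I_{\omega1}$ is an initial segment of $J_1$, and $I_{\omega2}$ is a final segment of $J_2$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction, starting from $I_\emptyset=I$. Suppose that $I_\omega$ is an interval. The sets $J_1$ and $J_2$ are open and disjoint. Any other $\lambda\in I_\omega$ gives a triple collision, at which $\phi_i\to2\pi(n_i+1)$ for both $i$.

For $\lambda\in J_1$, let $\sigma(\lambda)<2\pi(n_2+1)$ be the value of $\phi_2$ when $\phi_1=2\pi(n_1+1)$. At this collision $D=u_2\sigma'$, so $\sigma$ is increasing, by I. Suppose that a component of $J_1$ has a left endpoint $\lambda_*\in I_\omega\setminus J_1$. Then $\lambda_*$ gives a triple collision. Following nearby orbits until just before that collision shows that $\sigma(\lambda)\to2\pi(n_2+1)$ as $\lambda\downarrow\lambda_*$. This is impossible for an increasing function, so $J_1$ is an initial segment. At a collision of electron $2$ we have $D=-u_1\delta\phi_1$, and the same argument with left and right exchanged applies to $J_2$.

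Now suppose that a component of $I_{\omega1}$ has a left endpoint $\lambda_*\in J_1\setminus I_{\omega1}$. On that orbit electron $1$ escapes along its new arc. Therefore electron $2$ does not escape, and $h_2<0$ for all $t\geq0$. Choose a time $t_*$ on the escaping arc at which $r_1>2$.

Let $\lambda\in I_{\omega1}$ be close to $\lambda_*$. Then $h_2<0$ on $[0,t_*]$, by continuity, and $h_2\leq-1/2$ from $t_*$ until the aphelion of electron $1$. Also $h_1<0$ throughout. By I, we have $f_1\delta r_1=\eta>0$ at that aphelion. Thus the height of the new arc increases with $\lambda$. (The height is a maximum attained at a single time, so its derivative is $\delta r_1$, even if electron $2$ collides at that time.) But the height tends to infinity as $\lambda\downarrow\lambda_*$, a contradiction. At an aphelion of electron $2$ we have $\eta=-f_2\delta r_2$, and the argument for $I_{\omega2}$ is symmetric.
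\end{proof}

\subsection{Expansion}
We next combine convexity with returns to a compact set.

\begin{proposition}[Expansion]\label{p=expand}
A monotone curve contains at most one point with a given infinite word in which both letters occur infinitely often.
\end{proposition}

\begin{proof}
Otherwise, by Proposition~\ref{p=convex}, all $\lambda$ in a nondegenerate interval $I'$ have this word. Enumerate the letters $1$ that are immediately followed by a $2$, and let $D_n(\lambda)$ be the value of $D$ at the $n$th of these collisions. There $r_2$ is uniformly bounded above, by Lemma~\ref{l=basic}(2) with the electrons exchanged, and $r_2\geq R_0$ for large $n$. So these collisions lie in a fixed compact subset of $\Sigma$. The value of $\phi_2$ at the $n$th collision varies by less than $2\pi$ over $I'$. Hence
\begin{equation}\label{e=bounded}
\sup_n\int_{I'}D_n(\lambda)\,d\lambda<\infty .
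\end{equation}

We claim that $D_n(\lambda)\to\infty$ whenever the initial vector $(D,\eta)$ is nonzero. If not, pass to a subsequence along which $D_n(\lambda)$ is bounded and the collision points converge. The orbit of the limit point has $R\geq R_0$ and $h_1,h_2\leq0$ for all time. By Lemma~\ref{l=basic}(3), it has aphelion times $s_1<s_2<0$.

Apply I to the limit orbit, and use continuity of the transition matrices. We obtain $c>0$ such that, for large $n$ in the subsequence, $Q$ is multiplied by at least $1+c$ between the aphelia corresponding to $s_1$ and $s_2$, and $D_n\geq c\sqrt Q$ with $Q$ evaluated at the second. Since $Q$ is positive and increasing along the positive aphelion times, it tends to infinity. Hence so does $D_n$, which proves the claim. By Fatou's lemma, this contradicts \eqref{e=bounded}.
\end{proof}

\begin{proof}[Proof of uniqueness in (1)]
Suppose that two marked trapped orbits have the same itinerary. Lift their phases so that corresponding collisions occur at the same values of the phases.

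The first orbit has an arc of height greater than $1$. Indeed, if an arc of electron $1$ has height at most $1$, then \eqref{e=aph} gives $h_2\geq-1/2$ at its aphelion. The current arc of electron $2$ then has height at least $2$. By symmetry, we may assume that the high arc belongs to electron $1$.

The aphelia of this arc and of the corresponding arc of the second orbit give points $z,z'\in\cA$. Label them so that $r_1(z)\leq r_1(z')$; then $r_1(z')>1$. Reversing time if necessary, we may assume that $\phi_2(z)\leq\phi_2(z')$. Join $z$ to $z'$ by first increasing $r_1$ and then increasing $\phi_2$. This path stays in $\cA$, so if $z\neq z'$ it is a monotone curve whose endpoints have the same word. This contradicts Proposition~\ref{p=expand}.
\end{proof}

\begin{proof}[Proof of existence in (1)]
Consider the monotone curve $p_1=p_2=0$, parametrized by $r_1\in(1,\infty)$. Call $\omega$ {\em full} if $I_{\omega1^n}$ and $I_{\omega2^n}$ are nonempty for every $n$. At the two ends of the curve, $r_2\to\infty$ and $r_1\to\infty$ respectively. So the empty word is full, by Lemma~\ref{l=basic}(2).

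Suppose that $\omega$ is full. Then $J_1$ and $J_2$ are nonempty, and the right endpoint of $J_1$ gives a triple collision. By II and Lemma~\ref{l=basic}(1), electron $1$ escapes on its new arc for nearby parameters in $J_1$. Therefore the right endpoint of $I_{\omega1}$ lies in $J_1$ and gives an escape of electron $1$. Parameters in $I_{\omega1}$ sufficiently near this endpoint lie in $I_{\omega12^n}$, for any given $n$. Thus $\omega1$ is full, and similarly so is $\omega2$. It follows that every $I_\omega$ is nonempty.

Given a sequence $(\omega_j)$ as in the theorem, choose for each $n$ an orbit in $I_{\omega_{-n}\cdots\omega_n}$, and mark the collision corresponding to $\omega_0$. Fix $k$, and consider the collisions numbered $-k,\dots,k$. Each arc that meets one of them contains a number of collisions of the other electron that is independent of $n$, for large $n$. By Lemma~\ref{l=basic}(2), these arcs have bounded heights and durations. By Lemma~\ref{l=away}, the corresponding orbit segments stay in a compact subset of $\Sigma$. Since collisions are transverse, every limit of the marked points has itinerary $(\omega_j)$.
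\end{proof}

\subsection{The Hopf argument}
Excursions toward infinity take a long time, so we speed them up. Let $\psi_\tau$ be the flow of $r_1r_2\sqrt R\,X$. It preserves the smooth volume obtained by dividing Liouville measure by $r_1r_2\sqrt R$. The following proposition is proved in the appendix.

\begin{proposition}[Local unstable manifolds]\label{p=pesin}
The set $\Lambda$ has finite volume. At almost every point of $\Lambda$, the Lyapunov exponents of $\psi_\tau$ exist and have sum zero. Almost every $z\in\Lambda$ with a positive exponent has a $C^1$ local unstable manifold $W(z)$, with the following properties.
\begin{enumerate}
\item $W(z)$ is tangent at $z$ to the sum of the Lyapunov spaces with positive exponents, and its points are backward asymptotic to $z$.
\item If $E\subset\Sigma$ is a null set, then $E\cap W(z)$ is null in $W(z)$ for almost every such $z$.
\end{enumerate}
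\end{proposition}

\begin{proof}[Proof of (3)]
By Lemmas~\ref{l=basic}(3) and \ref{l=capture}, it suffices to show that $\Lambda$ is null. Suppose that it is not.

Almost every orbit in $\Lambda$ passes through a point $z_0\in\cA$ with $r_2>0$, where the flow is transverse to $\cA$. By the ergodic theorem, we may assume that the orbit returns to every neighborhood of $z_0$ with positive frequency in both directions of the time $\tau$. After each sufficiently close return, $Q$ gains a definite factor on the positive quadrant. Hence there is a positive Lyapunov exponent. The exponent along the flow vanishes and the sum is zero, so exactly one exponent is positive.

An unstable vector at $z_0$ has $Q>0$. Otherwise, applying the inverses of the positive transition matrices would make $Q$ negative and bounded away from zero at past returns, whereas the vector is contracted in the past. Thus, for almost every $z\in\Lambda$, a short piece of $W(z)$ projects along the flow to a monotone curve.

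Almost every $z\in\Lambda$ is backward recurrent. The points of $W(z)$ then come arbitrarily close to $z$ in the distant past, so $W(z)\subset\Lambda^-$. Apply Proposition~\ref{p=pesin}(2) to the null set $\Lambda^-\setminus\Lambda$. We obtain a monotone curve on which almost every point is trapped.

Choose two trapped points on this curve. Their words differ, by Proposition~\ref{p=expand}. By Proposition~\ref{p=convex}, applied to the longest common prefix, some parameter between them gives a triple collision. All nearby orbits enter the region $R<R_0$, and so none of them is trapped, by Lemma~\ref{l=away}. This contradiction proves (3) and completes the proof of Theorem~\ref{t=criterion}.
\end{proof}

\section{Bounds on solutions of the Riccati equation}\label{s=barriers}

In this section we prove the main estimate.

\begin{theorem}\label{t=positive}
Assumption I holds for $0<\eps\leq1/2$.
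\end{theorem}

Wherever $p_1p_2<0$, the function $S=0$ is a barrier with $\Delta[S]>0$. The work lies in crossing the intervals on which the electrons rise together or fall together.

\subsection{A family of barriers}
For a function $b\geq0$ along an orbit, put
$$
S_b=\frac{bf_2\,p_2}{b+f_2},\qquad
\cD[b]=b(b+f_2)-(\dot b+\kappa p_1)p_2-2r_1b^2p_2^2 .
$$
If $b$ is continuous through a collision of electron $1$, then so is $S_b$.

\begin{lemma}\label{l=b}
If $0\leq b\leq\eps/R^2$, then $(1+b/f_2)^2\Delta[S_b]\geq\cD[b]$.
\end{lemma}

\begin{proof}
Write $\nu=b/f_2$, so that $S_b=bp_2/(1+\nu)$. Using $\dot f_2=-K_2p_2+\kappa p_1$, we find
$$
-(1+\nu)^2\dot S_b=b(b+f_2)-\dot bp_2+\nu^2(K_2p_2^2-\kappa p_1p_2).
$$
Adding the other three terms of $\Delta$ gives
$$
(1+\nu)^2\Delta[S_b]=b(b+f_2)-(\dot b+\kappa p_1)p_2+\Big(\frac{2\kappa b}{f_1}-\frac{K_1b^2}{f_1^2}\Big)p_2^2 .
$$
Put $e=\eps x^2$, so that $f_1=(1-e)/r_1^2$. Since $K_1\leq2/r_1^3$ and $r_1b\leq\eps x/R\leq(1-e)/R$, we have
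$$
b\Big(\frac{K_1}{f_1^2}-2r_1\Big)\leq\frac{4e\,r_1b}{(1-e)^2}\leq\frac{4e}{R(1-e)}=\frac{2\kappa}{f_1}.
$$
The lemma follows.
\end{proof}

The estimates below do not use the value of $H$. We may therefore rescale so that $R=1$, or so that $r_2=1$, at the time under consideration.

\subsection{Falling together}

\begin{lemma}\label{l=fall}
Let $b=\eps\beta/R^2$, where $\beta=0.4+0.3y^2$. Then $\cD[b]\geq0$ wherever $h_1\leq0$. At a collision of electron $1$, $b=0.7\eps/r_2^2$.
\end{lemma}

\begin{proof}
Take $R=1$, so that $\dot y=xp_2-yp_1$ and $p_1^2\leq2/x$. Then
$$
\cD[b]/\eps=N-1.2\,x(1+y)\,p_1p_2+d\,p_2^2,
$$
where $N=\beta(y^{-2}-\eps+\eps\beta)$ and $d=2\beta-0.6xy-2\eps x\beta^2$. Since $\eps\leq1/2$,
$$
N\geq\beta y^{-2}(1-0.3y^2+0.15y^4)\geq0.85\,\beta y^{-2}.
$$
Also $x\beta^2\leq0.16$, because $(1+0.75y^2)^2\leq1+y+y^2+y^4\leq1/x$. Hence
$$
d\geq0.64-0.6y+1.2y^2\geq0.4+0.8y^2,\qquad \beta d\geq0.16+0.44y^2\geq0.53\,y .
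$$
Thus $4Nd\geq1.8/y$. The maximum of $y(1-y)(1+y)^2$ on $[0,1]$ is attained at $y=(1+\sqrt{17})/8$ and is less than $5/8$. Therefore
$$
\big(1.2\,x(1+y)p_1\big)^2\leq2.88\,x(1+y)^2\leq1.8/y\leq4Nd ,
$$
and the quadratic polynomial in $p_2$ is nonnegative.
\end{proof}

\subsection{A single collision}

\begin{lemma}\label{l=single}
Suppose that both electrons fall on $(t_0,t_1)$, that electron $1$ collides at $t_1$, and that it then rises to an aphelion at $t_2$. Suppose also that electron $2$ falls, with $h_2\leq0$, throughout $(t_0,t_2)$. Then there is a barrier on $[t_0,t_2]$ that vanishes at $t_0$ and on a neighborhood of $t_2$.
\end{lemma}

\begin{proof}
Let $b(t)=-\int_{t_0}^t\kappa p_1\,ds$, which is positive on $(t_0,t_1]$. The derivative of $b-\eps/R^2$ is $\kappa p_2\leq0$, so $b\leq\eps/R^2$. As long as $b\geq0$, we have
$$
2r_1bp_2^2\leq\frac{4\eps r_1}{r_2R^2}\leq\frac{\eps}{r_2^2}\leq f_2 ,
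$$
and hence $\cD[b]\geq0$.

Compare the fall and the rise of electron $1$ at equal values of $r_1$. The value of $R$ is smaller during the rise. Since $dh_1/dr_1=\eps/R^2$, the speed is greater during the rise, so electron $1$ regains the position $r_1(t_0)$ before $t_2$. Since $\kappa$ is also greater during the rise, $b$ is negative by that time. Let $t_3\in(t_1,t_2)$ be its first zero after $t_1$. Take $S=S_b$ on $[t_0,t_3]$ and $S=0$ on $[t_3,t_2]$.
\end{proof}

\subsection{Two successive collisions}

\begin{lemma}\label{l=double}
Suppose that electron $1$ collides at $t_1$, that electron $2$ collides at $t_2>t_1$, and that $p_1>0>p_2$ on $(t_1,t_2)$. Suppose also that $p_2<0$ and $h_2\leq0$ at $t_1$. Let $t_*\in(t_1,t_2)$ be the time at which $r_1=r_2$. Then there is a continuous, piecewise $C^1$ function $b$ on $[t_1,t_*]$ with $0\leq b\leq\eps/R^2$ and $\cD[b]>0$, such that $b(t_1)=0.7\eps/r_2^2$ and $b(t_*)=0$.
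\end{lemma}

\begin{proof}
Put $q=-p_2$ and $w=r_1/r_2$. The ratio $w$ increases from $0$ to $1$. Define
$$
G(w)=\min\Big(\frac3{10},\frac{9-2w}{28}\Big),\qquad B(w)=\frac1{(1+w)^2}-G(w),
$$
$$
\frac1\Omega=\frac{r_2^2}{q}+\frac{r_1r_2}{p_1},\qquad b=\frac{\eps B\,\Omega}{q}.
$$
The corner of $G$ is at $w=0.3$, and $B$ decreases from $0.7$ to $0$. Moreover $\Omega/q\leq r_2^{-2}$, with equality at $t_1$. It remains to prove that $\cD[b]>0$.

Take $r_2=1$ at the time $t$ under consideration. Then
$$
\cD[b]=b^2+\frac d{dt}(bq)+\kappa p_1q-2w(bq)^2,\qquad \dot w=p_1+wq=\frac{p_1q}\Omega,
$$
$$
\frac d{dt}\frac1\Omega=-1-\frac{f_2}{q^2}-\frac{wq}{p_1}+\frac{wf_1}{p_1^2}.
$$
Since $p_1q/\Omega^2=(p_1+wq)^2/(p_1q)\geq4w$, we obtain
\begin{equation}\label{e=F}
\frac{\cD[b]}{\eps B\Omega^2}\geq F:=\frac{4w|G'|}B+1+\frac{1-\eps G}{q^2}+\frac{wq}{p_1}-2\eps wB-\frac{wf_1}{p_1^2}.
\end{equation}

{\em Step 1: a lower bound for $p_1$.} Let $T=\sqrt2/3$. Since $h_2\leq0$, we have $|\frac d{dt}r_2^{3/2}|\leq1/T$. Hence $r_2(t+s)\geq1-s/T$ for $0\leq s\leq T$, and in particular $p_1(t+T)\geq0$. By concavity, $r_1(t+s)\leq w+p_1s$, where $p_1=p_1(t)$. The function $f_1$ decreases with $r_1$ and increases with $r_2$, so
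$$
p_1\geq\int_0^T\Big(\frac1{(w+p_1s)^2}-\frac{\eps}{(w+p_1s+1-s/T)^2}\Big)ds=\frac{T(1-\eps x)}{w(w+p_1T)} .
$$
In terms of $k=w/(\sqrt2\,p_1)$, this says that
\begin{equation}\label{e=k}
2(1-\eps x)k^2\leq w^3(1+3k).
\end{equation}
As $\eps x\leq1/4$, it follows that $k\leq2.3$. It also follows that
\begin{equation}\label{e=rho}
\frac{wf_1}{p_1^2}=\frac{2(1-\eps x^2)k^2}{w^3}\leq\rho\,(1+3k),\qquad\text{where }\rho=\frac{1-\eps x^2}{1-\eps x}.
\end{equation}
For $\eps,x\leq1/2$, the function $\rho$ increases in both variables, and so $\rho\leq7/6$.

{\em Step 2: the terms involving $q$.} Write $q=\sqrt2\,v$, where $0<v\leq1$. The third and fourth terms of $F$ have sum at least $M=0.425v^{-2}+2kv$. We claim that
\begin{equation}\label{e=M}
M\geq0.425+2k\ \text{ if }k\leq0.425,\qquad M\geq0.425+1.5k\ \text{ if }k\leq2.3 .
\end{equation}
The first inequality follows from $v^{-2}-1\geq2(1-v)$. The second is linear in $k$ and is clear for $k=0$. For $k=2.3$, the inequality of arithmetic and geometric means gives $M\geq3(0.425\cdot2.3^2)^{1/3}>3.9$, which suffices.

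{\em Step 3: bounds for $B$.} The function $w^2/(1+w)^2$ is less than $0.054$ at $w=0.3$, and its derivative is at most $8/27<0.3$. So for $0.3\leq w\leq1$,
\begin{equation}\label{e=B}
w^2B\leq0.3w-0.036-\frac{w^2(9-2w)}{28}\leq0.044 .
\end{equation}
(The cubic has its maximum $0.0438\ldots$ at the root $0.578\ldots$ of $w^2-3w+1.4$.) Furthermore, $wB\leq0.1$ on $[0,1]$. For $w\geq0.44$ this follows from \eqref{e=B}. For $w\leq0.44$ it follows from $G\geq0.29$ and the tangent line bound $w/(1+w)^2\leq(3+9w)/32$.

{\em Step 4: conclusion.} If $w<0.3$, then $x<3/13$. Hence $\rho\leq1.11$, and \eqref{e=k} gives $k\leq0.15$. By \eqref{e=rho} and \eqref{e=M},
$$
F\geq1.325+2k-1.11(1+3k)=0.215-1.33k>0 .
$$
If $w>0.3$, then $|G'|=1/14$, and \eqref{e=B} and \eqref{e=k} give
$$
\frac{4w|G'|}B\geq6.48\,w^3\geq\frac{9.72\,k^2}{1+3k}.
$$
Therefore
$$
F\geq\frac{9.72\,k^2}{1+3k}+1.325+1.5k-\frac76(1+3k)\geq\frac{3.72k^2-1.526k+0.158}{1+3k}.
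$$
This is positive, because $1.526^2<2.33<4\cdot3.72\cdot0.158$.
\end{proof}

\subsection{Proof of Theorem~\ref{t=positive}}
By induction on the aphelion times, it suffices to consider the segment from $t_0$ to the next aphelion time. Record the signs of $(p_1,p_2)$ along it. Each collision changes a $-$ to a $+$, and no other change occurs. Up to exchange of the electrons, there are four cases.
\begin{enumerate}
\item[(a)] $(-,+)$. Take $S=0$.
\item[(b)] $(-,-),(+,-)$. Use Lemma~\ref{l=single}.
\item[(c)] $(-,+),(+,+)$. This is the time reversal of (b).
\item[(d)] $(-,-),(+,-),(+,+)$. Use $S_b$, taking $b$ from Lemma~\ref{l=fall} until the first collision, and from Lemma~\ref{l=double} from then until $r_1=r_2$. The two functions agree at the collision, and the second ends at $0$. On the rest of the segment, use the same construction with time reversed and the electrons exchanged.
\end{enumerate}
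In each case we obtain a barrier that is nonpositive at the beginning and nonnegative at the end, with $\Delta[S]>0$ on a subinterval. Lemma~\ref{l=barrier} gives $D>0$ after $t_0$, and $\eta=Y+SD>0$ at the end.

The time $t_1$ may lie inside the segment. This causes no difficulty: since $h_i$ is monotone during each rise and each fall, the proof that $\Delta[S]\geq0$ at a given time needs $h_1,h_2\leq0$ only at that time. Finally, if there is no next aphelion time, then both electrons fall to a triple collision, and Lemma~\ref{l=fall} suffices. \qed

\section{Close encounters and the proof of Theorem~\ref{t=main}}\label{s=final}

\begin{proposition}\label{p=close}
Assumption II holds for $0<\eps\leq1/2$.
\end{proposition}

\begin{proof}
Otherwise there are orbits as in II, with collisions at $t=0$ and $r_2(0)=a_n\to0$, on which electron $1$ does not escape along its next arc. Rescale them so that $r_2(0)=1$. Their energies are now $-a_n$, and $|p_2(0)|\leq\sqrt2$. A subsequence therefore converges to a regularized solution of energy zero.

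The falls begin where $R\geq1/(2a_n)$, and $|\frac d{dt}r_i^{3/2}|\leq3/\sqrt2$ during them, so their durations tend to infinity. Thus, in the limit, both electrons fall with $h_i\leq0$ for all $t<0$. In particular, $r_i\to\infty$, $p_i\to0$ and $h_i\to0$ as $t\to-\infty$.

We claim that $r_1<r_2$ for all $t\leq0$. Otherwise consider the last negative time at which $r_1=r_2$. There $p_1<p_2$, since equality would force $r_1\equiv r_2$. The function $r_1-r_2$ is convex wherever it is positive. So $p_1-p_2$ stays below a negative constant at all earlier times, contradicting $p_i\to0$.

Let $h^-(r)$ and $h^+(r)$ be the values of $h_1$ when $r_1=r$, during the fall and the subsequent rise respectively. By the claim,
$$
h^-(r)=-\eps\int_r^\infty\frac{dr_1}{R^2}>-\frac{\eps}{4r}.
$$
As long as $r_2$ is smaller during the rise than it was at the same value of $r_1$ during the fall, $h^+-h^-$ is positive and increasing, and electron $1$ keeps rising. This condition holds until electron $2$ collides. By the claim, it continues to hold afterwards as long as $r_2<r_1$.

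Suppose that there is a first later time at which $r_1=r_2=r$. There $p_2\geq p_1>0$, so $h_2\geq h_1$. Since the energy is zero, $h^+(r)\leq-\eps/(4r)<h^-(r)$, a contradiction.

Hence electron $1$ rises forever, and $h^+$ has a positive limit. At some finite time, then, $p_1>0$ and $h_1>0$. The same is true on the approximating orbits for large $n$, so on them electron $1$ escapes, contrary to their choice.
\end{proof}

Theorem~\ref{t=positive} and Proposition~\ref{p=close} verify the assumptions of Theorem~\ref{t=criterion} for $\eps=1/Z\leq1/2$. This proves Theorem~\ref{t=main}. \qed

\section{Appendix: Proof of Proposition~\ref{p=pesin}}

We use the following special case of \cite[Parts I and II]{KS}; compare \cite[Appendix B]{BMW}. Let $V$ be an open subset of a compact Riemannian manifold, and let $d(z)$ be the distance from $z$ to the complement of $V$. Let $\Phi$ be a smooth diffeomorphism onto its image, with $\Phi$ and $\Phi^{-1}$ both defined on $V$. Let $\mu$ be an absolutely continuous invariant probability measure on $V$. Suppose that there are constants $C,a>0$ such that:
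\begin{enumerate}
\item[(A)] $\mu\{d<\delta\}\leq C\delta^a$ for all $\delta>0$;
\item[(B)] the first and second derivatives of $\Phi^{\pm1}$ at $z$ are bounded by $Cd(z)^{-C}$.
\end{enumerate}
Then the Lyapunov exponents exist $\mu$-almost everywhere, and there are local unstable manifolds satisfying (1) of Proposition~\ref{p=pesin} and the absolute continuity property (2).

\subsection{Coordinates at infinity}
Put
$$
V=\{R>R_0/2,\ \ r_1p_1^2<3,\ \ r_2p_2^2<3\}\subset\Sigma .
$$
On $\Lambda$ we have $R\geq R_0$ and $r_ip_i^2\leq2$, so $\Lambda\subset V$. Any part of $V$ on which $R$ is bounded has compact closure in $\Sigma$. The rest of $V$ lies in two symmetric ends.

In the end where $r=r_2$ is large, write $p=p_2$ and $\phi=\phi_1$, and use $(\phi,p,1/r)$ as coordinates. They extend across $1/r=0$, which lets us regard $V$ as an open subset of a compact Riemannian manifold. By \eqref{e=reg}, $r_1/\sin^2(\phi/2)$ is smooth and positive in these coordinates. It follows that the flow $\psi_\tau$ satisfies
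\begin{equation}\label{e=end}
\frac{dr}{d\phi}=F_1p,\qquad\frac{dp}{d\phi}=\frac{F_2}{r^2},\qquad\frac{d\tau}{d\phi}=\frac{F_3}{r^{3/2}},
\end{equation}
where the $F_j$ are smooth functions of $(\phi,p,1/r)$ and $F_3>0$. Its invariant volume is $F_3r^{-3/2}\,dr\,dp\,d\phi$.

\subsection{Verifying (A) and (B)}
In the end we have $|p|\leq\sqrt{3/r}$, so the volume of $V\cap\{R>\varrho\}$ is $O(1/\varrho)$. Thus $\Lambda$ has finite volume. If this volume is zero, there is nothing more to prove. Otherwise let $\mu$ be its normalized restriction to $\Lambda$. We have $d\leq C/R$ on $V$ and $d\geq1/(CR)$ on $\Lambda$. This gives (A).

For (B), take an initial point in the end with $r=r_0$ large, and put
$$
r=r_0\hat r,\qquad p=r_0^{-1/2}\hat p,\qquad \phi=r_0^{3/2}s .
$$
Then \eqref{e=end} becomes
$$
\frac{d\hat r}{ds}=F_1\hat p,\qquad\frac{d\hat p}{ds}=\frac{F_2}{\hat r^2},\qquad\frac{d\tau}{ds}=\frac{F_3}{\hat r^{3/2}} .
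$$
Consider the region $1/2\leq\hat r\leq2$, $|\hat p|\leq2$. There the right sides and their derivatives in $(\hat r,\hat p)$ are bounded independently of $r_0$, while each derivative in $s$ costs a factor $r_0^{3/2}$. Also $d\tau/ds$ is bounded below.

Hence there is $\tau_0>0$, independent of $r_0$, such that the solution stays in this region for $|\tau|\leq\tau_0$. By Gronwall's inequality, its first two derivatives with respect to the initial data, and to the initial and final values of $s$, are bounded by a power of $r_0$. Solving $\tau=\pm\tau_0$ for the final value of $s$, and returning to the coordinates $(\phi,p,1/r)$, preserves bounds of this form.

On the rest of $V$ we use compactness, decreasing $\tau_0$ if necessary. Since $R\leq C/d$, condition (B) holds for $\Phi=\psi_{\tau_0}$. Finally, $\Phi$ preserves a smooth volume and almost every point is recurrent, so the Lyapunov exponents have sum zero. \qed

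\end{document}
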